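\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathcal C}
\newcommand{\OO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\cx}[1]{[\![#1]\!]}

\begin{document}

\title{The isotopy problem for surfaces in three-space is PSPACE-hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Normal surface theory decides whether a two-sided surface in a $3$-manifold is compressible, but its argument does not apply to one-sided surfaces. We show that deciding whether a connected surface in $\R^3$ is compressible is PSPACE-hard. So is deciding whether two surfaces in $\R^3$ are isotopic, even if both are closed and orientable, and whether two spanning surfaces of a link become smoothly isotopic in the $4$-ball.

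Our surfaces span links in twisted $I$-bundles. We tell them apart with the homology of Asaeda, Przytycki and Sikora, which we transfer to $\R^3$ by twisting the handles of the bundle. We also prove an unconditional exponential lower bound on the length of isotopies of surfaces in a handlebody.
\end{abstract}

\maketitle

\section{Introduction}

Haken's theory of normal surfaces \cite{Ha,Ma} decides whether a two-sided surface is compressible, and Lackenby \cite{L2} showed that incompressibility of the boundary of a $3$-manifold has certificates of polynomial size. These methods do not apply to one-sided surfaces, which can be incompressible without being $\pi_1$-injective \cite{Ru}. The isotopy problem for surfaces in $\R^3$ is also poorly understood. It contains the equivalence problem for knots, and an algorithm for closed surfaces of genus two was found only recently \cite{Ba}. Finding a surface of prescribed genus is NP-hard \cite{AHT,BMW}. However, for deciding whether two given three-dimensional objects are the same, the best lower bound we know of is the reduction from graph isomorphism in \cite{L1}. In particular, to our knowledge it has been open whether compressibility and isotopy of surfaces in $\R^3$ belong to NP. In this paper we prove that both problems are PSPACE-hard (Theorem \ref{main}). Hence neither lies in NP or in co-NP, unless $\mathrm{NP}=\mathrm{PSPACE}$.

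Our tool is the homology of links in $I$-bundles over surfaces of Asaeda, Przytycki and Sikora \cite{APS}. Its defining feature is that nontrivial circles carry labels which do not count towards the quantum grading. We use this feature, including the rule for circles that bound M\"obius bands, over non-orientable surfaces. We recall it in Section \ref{s_hom}.

In Section \ref{s_graph}, we associate a link with every graph and a spanning surface with every orientation of that graph. Reversing an edge without changing the number of sinks is an isotopy, and creating a sink is a compression.

In Sections \ref{s_top} and \ref{s_transfer}, we construct a functional on the top homology group of the link in its $I$-bundle and pull it back to Khovanov homology in $\R^3$. This gives an exact criterion for our surfaces to be incompressible.

In Section \ref{s_complexity}, we encode Turing machines in graphs and deduce the hardness results. In Section \ref{s_length}, we give isotopic surfaces in a handlebody between which every isotopy is exponentially long. The longer arguments are collected in Section \ref{s_proofs}.

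Several ingredients come from earlier work. That long twists behave in Khovanov homology like $1$-handles is due to Rozansky \cite{Ro}; see also Willis \cite{Wi}. We prove the form of it that we need. Khovanov homology has been used to distinguish spanning surfaces in \cite{SS,HKMPS}, and the relation between incompressible surfaces and Bar-Natan's relations goes back to \cite{AF}. Moving sinks is a form of the sliding token puzzle of Hearn and Demaine \cite{HD}, and our encoding of machines by words follows Wrochna \cite{Wr}.

We do not prove that our problems lie in PSPACE. Our results also say nothing about knots, or about closed surfaces that are required to be connected.

\section{Homology of links and classes of surfaces}\label{s_hom}

All homology groups have coefficients in $\Z/2$. Let $F$ be a compact surface with non-empty boundary. A circle in $F$ is \emph{trivial} if it bounds a disk. For a crossingless diagram $S\subset F$, let $C(S)$ be the tensor product of a copy of $A=(\Z/2)[x]/(x^2)$ for each trivial circle and a copy of $W=\langle w_+,w_-\rangle$ for each nontrivial one. (The labels $1$ and $x$ are written $-$ and $+$ in \cite{APS}.)

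A saddle $S\to S'$ induces a map $C(S)\to C(S')$. It is Khovanov's product or coproduct if all circles involved are trivial, and zero if all are nontrivial. The remaining cases are those of \cite[Table 2.1]{APS}:
$$\begin{array}{ll}
1\otimes w\mapsto w,\ \ x\otimes w\mapsto0; & w\mapsto x\otimes w;\\
1\mapsto w_+\otimes w_-+w_-\otimes w_+,\ \ x\mapsto0;\qquad & w_\pm\otimes w_\mp\mapsto x,\ \ w_\pm\otimes w_\pm\mapsto0;\\
1\mapsto w_++w_-,\ \ x\mapsto0; & w_\pm\mapsto x.
\end{array}$$
In the last line, the nontrivial circle bounds a M\"obius band.

The maps of disjoint saddles commute \cite[Section 11.2]{APS}. Hence the smoothings of a diagram $D\subset F$ form a complex, whose homology $H(D)$ is an invariant of the link in the orientable $I$-bundle over $F$. If $F$ is a disk, it is Khovanov homology. We give a positive smoothing the degree $-\frac12$ and a negative one the degree $\frac12$, so that the differential has degree one. The word ``degree'' refers to this grading unless stated otherwise.

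Let $\tau$ be the number of labels $x$ minus the number of labels $1$. Every saddle map raises $\tau$ by one. For a point $p$ of a diagram, the \emph{dot} $x_p$ multiplies by $x$ if $p$ lies on a trivial circle, and is zero otherwise. By the formulas above, dots commute with saddle maps, and dots on the two arcs joined by a saddle have the same composition with it. We write $\m H=\sum_px_pH$.

We write $\cx T$ for Bar-Natan's complex of a tangle $T$, and we use delooping and Gaussian elimination as in \cite{BN1,BN2}.

A dotted link cobordism in $S^3\times[0,1]$, orientable or not, induces a map of Khovanov homology that depends only on its smooth isotopy class rel boundary \cite{J,BN1,MWW,LS}. Dots slide freely along the cobordism. A cobordism with a neck induces the sum of the two maps obtained by cutting the neck and putting a dot on one of the two new disks. In particular, a compact surface $\Sigma\subset\R^3$, pushed into $B^4$, has a class $[\Sigma]\in H(\partial\Sigma)$.

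We call $\Sigma$ \emph{compressible} if some embedded disk meets it exactly in a boundary curve which bounds no disk in $\Sigma$.

\begin{lemma}\label{neck}
If $\Sigma\subset\R^3$ is compressible and has no closed components, then $[\Sigma]\in\m H(\partial\Sigma)$.
\end{lemma}

\begin{proof}
Cut the neck given by the compressing disk. A dot on a component with boundary slides to $\partial\Sigma$, so that term lies in $\m H(\partial\Sigma)$. Suppose the dot lies on a closed component $Q$. Then $Q$ is not a sphere. We can push $Q$ deeper into $B^4$ than the other components, so it contributes a scalar factor. This scalar has quantum degree $\chi(Q)-2\ne0$, and therefore it vanishes.
\end{proof}

\section{The link and the surfaces of a graph}\label{s_graph}

Let $\sigma_i$ be the generator of the braid group on four strands whose positive smoothing is the identity, and let $e_i$ be its negative smoothing. Put
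$$\delta=\sigma_1\sigma_2\sigma_3,\qquad Y=\sigma_1\sigma_2\sigma_1,\qquad \Delta=\delta Y=Y\sigma_3\sigma_2\sigma_1.$$
Thus $\Delta$ is the half twist. Since $\Delta^2=\delta^4$ is central, $\delta^{2m+1}=Y\Delta^m$ for odd $m$.

Let $G$ be a finite connected graph without loops, possibly with multiple edges, and with edge set $E\ne\emptyset$. Draw in the plane disjoint disks for its vertices and bands for its edges. Different bands may pass over one another. In the disk of each vertex draw a thin annulus, the \emph{necklace}. Cut it once for each incident edge, and lead the two ends into the band of that edge as two \emph{tongues}. The pieces of the necklace are called \emph{beads}.

The two tongues are bounded by four strands, numbered $1,2,3,4$ from left to right. Joining these strands by the matching $\beta=(14)(23)$ repairs the cut. Joining them by $\alpha=(12)(34)$ leaves it open.

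Run four parallel strands along each band, and let $c$ be the number of crossings between strands of different bands. Fix an odd integer $m\ge c/2+2$ and insert $\delta^{2m+1}$ into each band, next to one of its ends. (This braid is unchanged when the band is turned end for end.) We obtain a link $L\subset\R^3$, which we view in two ways.

First, let $F$ be the abstract union of the disks and bands, with a half twist in every band. Let $D\subset F$ be the diagram with the braid $Y$ in each band. Then $L=\iota(D)$, where $\iota\colon F\to\R^3$ gives each band $m$ half twists. The surface $F$ is non-orientable if $G$ has an odd cycle.

Second, thicken the disks and bands to a handlebody $V\subset\R^3$. One strand of $\delta$ passes on one side of the other three. Hence $L$ can be placed on $\partial V$, with four strands spiralling around each handle and advancing one position for each factor $\delta$. Choose a meridian disk $E_e$ in the handle of each edge $e$. There are two ways to join the points of $L\cap E_e$ by disjoint arcs in $E_e$. Since $2m+1$ is odd, each looks like $\alpha$ from one end of $e$ and like $\beta$ from the other.

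Given an orientation $o$ of $G$, choose in each $E_e$ the arcs that look like $\beta$ from the head of $e$. The disks $E_e$ cut $V$ into balls, one for each vertex $v$. On the boundary of that ball, $L$ and the arcs form closed curves. There are two of them, \emph{inner} and \emph{outer}, if $v$ is a sink. Otherwise there is one for each edge leaving $v$. Capping these curves by disjoint disks in the balls gives a surface $\Sigma_o\subset V$ with boundary $L$, well defined up to isotopy. It consists of disks joined by two \emph{ribbons} in each handle. If $k(o)$ is the number of sinks, then
\begin{equation}\label{chi}
\chi(\Sigma_o)=2k(o)-|E|.
\end{equation}

A \emph{flip} of $o$ is an orientation that differs from $o$ on one edge. The flip is \emph{level} if it has the same number of sinks.

\begin{proposition}[Proof in Section \ref{p_flip}]\label{flip}
Let $o'$ be a flip of $o$.

{\rm(1)} If the flip is level, then $\Sigma_o$ and $\Sigma_{o'}$ are isotopic in $V$ rel $L$.

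{\rm(2)} If $k(o')>k(o)$, then $\Sigma_o$ is compressible in $V$.
\end{proposition}

\begin{proposition}[Proof in Section \ref{p_flip}]\label{conn}
Suppose that $G$ contains a triangle, and that every vertex is an end of a double edge whose two bands are adjacent at both ends. Then every $\Sigma_o$ is connected and non-orientable.
\end{proposition}

\section{The top homology group in the $I$-bundle}\label{s_top}

Among the smoothings of $Y$, only $e_1\cdot1\cdot e_1$ has a closed circle. Deloop it, and cancel its two summands against $1\cdot1\cdot e_1$ and $e_1e_2e_1$. This gives
\begin{equation}\label{Y}
\cx Y\simeq\big(\,1\longrightarrow e_1\oplus e_2\longrightarrow e_1e_2\oplus e_2e_1\,\big),
\end{equation}
in degrees $-\frac32,-\frac12,\frac12$, with all six components of the differential being saddles. The same cancellation applies to the complex of $D\subset F$.

A \emph{state} of $D$ is now a choice of one of these five terms in each band. We give the terms the \emph{depths} $2,1,1,0,0$, and the depth of a state is the sum over all bands.

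Each term other than $1$ has two through strands. We call the short arc between them its \emph{waist}. Surgery along the waists of $e_1$, $e_2$, $e_1e_2$, $e_2e_1$ leaves at the two ends of the band the matchings
$$(\alpha,\alpha),\qquad(\beta,\beta),\qquad(\alpha,\beta),\qquad(\beta,\alpha),$$
respectively. We therefore identify the states of depth $0$ with the orientations of $G$, each edge pointing to its $\beta$ end. The homology of $D$ in its highest degree, $h_0=|E|/2$, is
$$H^{h_0}(D)=\operatorname{coker}\Big(d\colon\bigoplus_{\text{depth }S=1}C(S)\longrightarrow\bigoplus_{o}C(o)\Big).$$

For a state $S$ without terms $1$, let $S^c$ be the result of surgery along all its waists. All circles of $S^c$ are trivial. Undoing the surgeries by saddles gives a map $\kappa'_S\colon C(S^c)\to C(S)$. Let $z_o\in H^{h_0}(D)$ be the class of $\kappa'_o(1\otimes\dots\otimes1)$.

A set $\C$ of orientations is \emph{closed} if its members all have the same number of sinks, no flip of a member has more sinks, and every level flip of a member belongs to $\C$.

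\begin{theorem}[Proof in Section \ref{p_functional}]\label{functional}
If $\C$ is closed, there is a linear map $\lambda\colon H^{h_0}(D)\to\Z/2$ which vanishes on $\m H^{h_0}(D)$ and satisfies $\lambda(z_o)=1$ for all $o\in\C$.
\end{theorem}

\section{Passing to $\R^3$}\label{s_transfer}

We shift the degree of the half twist on $j$ strands by $-j/4$. This accounts for the half twists in the framings of its strands. From now on, these shifts are included in $H(L)$ and in $H(\iota S)$, for $S\subset F$.

\begin{theorem}[Proof in Sections \ref{p_twist} and \ref{p_transfer}]\label{transfer}
The classes $[\Sigma_o]$ lie in $H^{h_0}(L)$. There is a linear map $\Phi\colon H^{h_0}(L)\to H^{h_0}(D)$ which commutes with the dots in the vertex disks and sends each $[\Sigma_o]$ to $z_o$.
\end{theorem}

\begin{corollary}\label{criterion}
For an orientation $o$ of $G$, the following are equivalent:
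\begin{enumerate}
\item $o$ belongs to a closed set;
\item $[\Sigma_o]\notin\m H(L)$;
\item $\Sigma_o$ is incompressible in $\R^3$.
\end{enumerate}
\end{corollary}

\begin{proof}
Dots preserve the degree, and every component of $L$ meets a vertex disk. Hence, given (1), the map $\lambda\Phi$ vanishes on the degree $h_0$ part of $\m H(L)$ but not on $[\Sigma_o]$. This gives (2). Lemma \ref{neck} shows that (2) implies (3). Given (3), the orientations obtained from $o$ by sequences of level flips form a closed set, by Proposition \ref{flip}.
\end{proof}

\section{Complexity}\label{s_complexity}

Consider a deterministic Turing machine with a given input, which halts without leaving a tape of $n$ cells. We assume that it accepts by erasing the tape and stopping at the first cell in a special halting state. Every language in PSPACE is decided by such a machine, with $n$ polynomial in the length of the input.

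\begin{proposition}[Proof in Section \ref{p_machine}]\label{machine}
For a fixed machine, one can construct in polynomial time a graph $G$ as in Proposition \ref{conn}, with $O(n)$ edges, and orientations $o,o'$ with the following properties.

{\rm(1)} Some flip of $o'$ has more sinks than $o'$.

{\rm(2)} If the machine accepts, then a sequence of level flips joins $o$ to $o'$.

{\rm(3)} If the machine rejects after $t$ steps, then $o$ belongs to a closed set. Moreover, some orientation can be reached from $o$ by level flips, but not by fewer than $t$ of them.
\end{proposition}

For a compact connected surface $\Sigma\subset\R^3$ with non-empty boundary, let $\Sigma^*$ be the following closed surface. It is the union of the boundary of a regular neighborhood of $\Sigma$ and the boundary of a much thinner regular neighborhood of $\partial\Sigma$.

\begin{proposition}[Proof in Section \ref{p_closed}]\label{closed}
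Let $\Sigma,\Sigma'$ be two such surfaces with negative Euler characteristic. They are ambient isotopic if and only if $\Sigma^*$ and $\Sigma'^*$ are.
\end{proposition}

\begin{theorem}\label{main}
The following problems about polyhedral surfaces in $\R^3$ are PSPACE-hard.
\begin{enumerate}
\item Given a compact connected surface, decide whether it is compressible.
\item Given two compact connected surfaces, decide whether they are ambient isotopic.
\item Given two closed orientable surfaces, not necessarily connected, decide whether they are ambient isotopic.
\item Given two compact connected surfaces, decide whether they become smoothly isotopic when their interiors are pushed into $B^4$.
\end{enumerate}
Problems {\rm(2)} and {\rm(4)} remain hard for surfaces with a common boundary, whether or not the isotopy is required to fix it.
\end{theorem}

\begin{proof}
Apply Proposition \ref{machine}, and put $\Sigma=\Sigma_o$ and $\Sigma'=\Sigma_{o'}$. The numbers $c$ and $m$ can be taken polynomial in $n$. Hence $\Sigma,\Sigma',\Sigma^*,\Sigma'^*$ can be built in polynomial time, in a cubical grid of polynomial size. The surfaces $\Sigma$ and $\Sigma'$ are connected. They have negative Euler characteristic by (\ref{chi}), since the graph of Section \ref{p_machine} has $n$ sinks in both orientations and more than $2n$ edges. By Proposition \ref{flip}(2), $\Sigma'$ is compressible.

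If the machine accepts, then $\Sigma$ and $\Sigma'$ are isotopic rel $L$ by Proposition \ref{flip}(1). So all four answers are positive, where in (1) we take $\Sigma$, and in (3) we take $\Sigma^*$ and $\Sigma'^*$.

If it rejects, then $\Sigma$ is incompressible by Corollary \ref{criterion}. Hence it is not ambient isotopic to $\Sigma'$, and $\Sigma^*$ is not ambient isotopic to $\Sigma'^*$ by Proposition \ref{closed}. Finally, an isotopy in $B^4$ would induce an automorphism of $H(L)$ preserving $\m H(L)$ and sending $[\Sigma]$ to $[\Sigma']$. This is impossible, since $[\Sigma']\in\m H(L)$ and $[\Sigma]\notin\m H(L)$.
\end{proof}

\section{The length of isotopies}\label{s_length}

The next statement needs no assumption about complexity classes.

\begin{theorem}[Proof in Section \ref{p_length}]\label{length}
For every $n$ there are a handlebody $V$, cut into balls by $O(n)$ disks, and two connected incompressible surfaces in $V$ with the same boundary, such that:
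\begin{enumerate}
\item each surface meets each disk in two arcs, and each ball in a union of disks;
\item the surfaces are isotopic rel boundary;
\item every generic isotopy rel boundary between them has at least $2^n$ saddle tangencies with the disks.
\end{enumerate}
\end{theorem}

Its proof shows that isotopies inside $V$ can be followed by elementary means. The role of homology in Theorem \ref{main} is to exclude shortcuts through the rest of $\R^3$ and through $B^4$.

\section{The proofs}\label{s_proofs}

\subsection{Flips (Propositions \ref{flip} and \ref{conn})}\label{p_flip}

Let $o'$ be the flip of $o$ at an edge $e$ with ends $u,v$. Changing the arcs in $E_e$ performs a band move on the curves of each of the two balls. Each move changes the number of curves by $\pm1$. By (\ref{chi}), the sum of the two changes is $2k(o')-2k(o)$. Thicken $E_e$ to a cylinder.

Suppose the flip is level. We may assume that it merges two curves at $u$ and splits one at $v$. Let $\Sigma$ consist of the disks of $\Sigma_o$ on the side of $u$, a saddle in the cylinder, and the disks of $\Sigma_{o'}$ on the side of $v$. If we add the cylinder to the ball of $u$, the saddle joins two different disks into one, so $\Sigma$ is isotopic to $\Sigma_{o'}$. If we add it to the ball of $v$, we see in the same way that $\Sigma$ is isotopic to $\Sigma_o$.

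Suppose $k(o')>k(o)$. Then both moves are splittings. So $\Sigma_o$ is isotopic to the surface made of the disks of $\Sigma_{o'}$ on both sides and two opposite saddles in the cylinder. This is $\Sigma_{o'}$ with a tube attached. The meridian of the tube bounds no disk in $\Sigma_o$, because $\Sigma_{o'}$ has no sphere components. This proves Proposition \ref{flip}.

For Proposition \ref{conn}, we claim that any two disks at the same vertex are joined by a path crossing an even number of ribbons.

Let $v$ be a sink, joined to $u$ by a double edge with adjacent bands. The bead at $u$ between these bands gives one disk of $\Sigma_o$. It enters one band as the left tongue and the other as the right tongue. So its two ribbons lead to the inner and the outer disk at $v$, which proves the claim at $v$.

If $u$ is not a sink, consecutive disks at $u$ are separated by an outgoing edge. The two ribbons of that edge end either on the same disk or on the two disks of a sink. The claim follows, and so $\Sigma_o$ is connected.

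Orient the strands in each vertex disk as the boundary of the necklace, and orient the disks of $\Sigma_o$ accordingly. The braid $\delta^{2m+1}$ moves each strand by an odd number of positions, so every ribbon reverses these orientations. By the claim, a triangle in $G$ gives a loop in $\Sigma_o$ crossing an odd number of ribbons. Hence $\Sigma_o$ is non-orientable. \qed

\subsection{The functional (Theorem \ref{functional})}\label{p_functional}

Let $S$ be a state without terms $1$. Color the necklaces black, and extend the coloring over the bands so that $S$ is the boundary of the black region. Call a vertex \emph{full} if all matchings at it are $\beta$. For an orientation, the full vertices are the sinks.

The necklace of a full vertex encloses a white disk. Every other white region meets $\partial F$, because at a matching $\alpha$ the inside of the necklace is connected to the side of the band. Let $B(S)$ be the union of the black region and these white disks. A disk in the interior of $F$ bounded by a circle of $S$ contains no other white regions. Therefore:
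\begin{itemize}
\item[($*$)] the trivial circles of $S$ are the inner circles of the full vertices and the boundaries of the disk components of $B(S)$.
\end{itemize}

In the term $e_1$, the tongue between strands $3$ and $4$ passes through the band, and the other tongue is capped at both ends. Since the band is half twisted, the through tongue is the right one as seen from either end. So every bead is attached to exactly one through tongue. Hence, if all bands carry $e_1$, the black region is a union of disjoint disks $P_e$, one for each edge $e$.

Orienting $e$ attaches one strip, which joins $P_e$ to the next disk around the necklace of the head of $e$. The term $e_2$ attaches the strips for both directions. Thus the black region of an orientation $o$ is a thickening of the graph of a map $E\to E$, and each of its components contains exactly one cycle. If that cycle is the necklace of a sink, the component of $B(o)$ is a disk. Otherwise it is an annulus or a M\"obius band. By ($*$), the state $o$ has exactly $2k(o)$ trivial circles.

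Choose once and for all a side of every two-sided cycle that can occur. Call a labeling \emph{standard} if:
\begin{itemize}
\item all trivial circles are labeled $1$;
\item each annulus has $w_+$ on the chosen side and $w_-$ on the other;
\item the boundary of each M\"obius band is labeled $w_+$.
\end{itemize}
Let $\lambda$ be $1$ on the standard labelings of the members of $\C$, and $0$ on all other labeled orientations. It vanishes on the images of dots.

To compute $\kappa'_o(1\otimes\dots\otimes1)$, first perform the saddles that join different disks, and then one saddle for each annulus or M\"obius band. By the formulas of Section \ref{s_hom}, the standard labeling occurs with coefficient $1$. So it remains to show that $\lambda d=0$.

Let $S$ have depth $1$, with the term $e_1$ or $e_2$ in the band of $e$. Its differential has two components, going to the orientations $o,o'$ given by the two directions of $e$. We may assume that $o\in\C$, and that $\lambda$ does not vanish on the component $C(S)\to C(o)$. We show that then $o'\in\C$, and that $\lambda$ takes the same values on the two components.

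Suppose the term is $e_1$. The black component containing $P_e$ is a disk, with boundary $Z$, and every other black component contains one cycle. If the strip of $o$ made a vertex full, it would split $Z$ into two trivial circles. One of them would be labeled $x$, and $\lambda$ would vanish. So $o$ has the same full vertices as $S$. Since $k(o')\le k(o)$, so does $o'$, and hence $o'\in\C$. Each of the two strips either merges $Z$ into another circle, or closes the disk up into an annulus or a M\"obius band. In all these cases, $\lambda$ takes the value $1$ on the image of the standard labeling of $S$, and $0$ on the images of the other labelings.

Suppose the term is $e_2$, and that $o$ directs $e$ from $v$ to $u$. Saddle maps raise $\tau$ by one, and the standard labeling of $o$ has $\tau=-2k(o)$. Hence $S$ has at least $2k(o)+1$ trivial circles. Its black region comes from that of $o$ by attaching a strip, which cannot increase the number of disk components of $B(o)$. By ($*$), the strip must therefore make $v$ full. Thus $v$ is a sink of $o'$. Since $k(o')\le k(o)$, the vertex $u$ is a sink of $o$, and $o'\in\C$.

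The component containing $P_e$ is then a disk in each of $B(o)$, $B(S)$ and $B(o')$. Each of the two saddles merges an inner circle with the boundary of this disk, and leaves all nontrivial circles alone. Again, on both components $\lambda$ detects exactly the standard labeling of $S$. \qed

\subsection{Twisted bands}\label{p_twist}

Let $T_4$ and $T_2$ be the complexes of the half twists on four and two strands, shifted as in Section \ref{s_transfer}. Thus $T_2=(1\to e)$ in degrees $-1,0$. Sliding a cup through a half twist creates one kink, which shifts the degree by $\frac12$. Hence, up to homotopy and with no shift,
\begin{equation}\label{slide}
T_4\cdot\text{cup}\simeq\text{cup}\cdot T_2,\qquad T_2\cdot\text{cup}\simeq\text{cup},
\end{equation}
where the position of the cup is reflected. Call a crossingless tangle \emph{split} if it has no through strands.

We use repeatedly that the terms of a complex may be replaced by homotopy equivalent complexes.

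\begin{lemma}\label{twist}
The complex $T_4^m$ is homotopy equivalent to a complex whose terms have degree at most $0$, and whose non-split terms have degree at most $-m$.
\end{lemma}

\begin{proof}
Let $m=1$, and expand $Y$ in $\Delta=Y\sigma_3\sigma_2\sigma_1$ by (\ref{Y}). Before the shift, the term $1$ contributes terms of degree at most $0$. Every other term has degree at most $\frac12$ and ends in $e_1$ or $e_2$. Second Reidemeister moves give
$$e_1\sigma_3\sigma_2\sigma_1=\sigma_3e_1e_2,\qquad e_2\sigma_3\sigma_2\sigma_1=e_2e_3\sigma_1.$$
In both cases the negative smoothing of the remaining crossing is split. So split terms have degree at most $1$, and the other terms have degree at most $0$. The shift by $-1$ gives the claim.

Now multiply a term of degree $h$ by $T_4$. By (\ref{slide}), a split term gives a split term of degree $h$. A term with two through strands gives a split term of degree $h$ and another term of degree $h-1$. The identity gives the complex just found, shifted by $h$. The lemma follows by induction.
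\end{proof}

Suppose that every band carries a split tangle in place of its twists. Retracting the caps along the bands is an isotopy of framed links to a crossingless diagram. So the homology of such a link is concentrated in degree $0$. In particular, $H(\iota S^c)=C(S^c)$ by (\ref{slide}). The saddles at the waists then induce a map
$$\kappa_S\colon C(S^c)\to H^0(\iota S).$$

\begin{lemma}\label{states}
{\rm(1)} For every state $S$, we have $H^h(\iota S)=0$ for $h>0$.

{\rm(2)} If $S$ has no terms $1$, then $\kappa_S$ is onto. Its kernel is the sum of the images of the maps $x_p+x_q$, where $p,q$ lie on the two arcs created by surgery along a waist.
\end{lemma}

\begin{proof}
(1) Replace the twists of every band by the complex of Lemma \ref{twist}. A choice of split terms in all bands contributes homology in degrees at most $0$. Any other choice is a diagram with $c$ crossings, shifted by at most $-m$. It contributes in degrees at most $c/2-m<0$.

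(2) Slide the twists of every band to the waist, where they become $T_2^m$. This complex is homotopy equivalent to
$$1\to e\to\dots\to e,$$
in degrees $-m,\dots,0$, and the last map is the sum of the dots on the two arcs of $e$ \cite{K,BN2}. Choices containing a term $1$ contribute homology only in degrees at most $c/2-m\le-2$. All other choices are shifted copies of $\iota S^c$. Hence $H^0(\iota S)$ is the stated quotient of $C(S^c)$.

It remains to identify the quotient map with $\kappa_S$. The first Reidemeister equivalence $e\to\cx{\sigma e}$ creates a circle labeled $1$ in the negative smoothing. Apply it $m$ times, and then apply the saddle $\sigma^me\to\sigma^m$. The result is the all-negative smoothing of $\sigma^m$, with its closed circles labeled $1$. This is the top term $e$ above.
\end{proof}

\subsection{The map $\Phi$ (Theorem \ref{transfer})}\label{p_transfer}

In the complex of $L$, replace every $\cx Y$ by (\ref{Y}), and filter by depth. A state $S$ of depth $r$ contributes $H(\iota S)$, shifted by $h_0-r$. By Lemma \ref{states}(1),
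$$H^{h_0}(L)=\operatorname{coker}\Big(\bigoplus_{\text{depth }S=1}H^0(\iota S)\longrightarrow\bigoplus_oH^0(\iota o)\Big),$$
where the map is a sum of saddle maps.

Let $S$ have depth at most $1$. The map $\kappa'_S$ kills the images of $x_p+x_q$, by the properties of dots in Section \ref{s_hom}. By Lemma \ref{states}(2), there is a unique map
$$\Phi_S\colon H^0(\iota S)\to C(S)\qquad\text{with}\qquad\Phi_S\kappa_S=\kappa'_S.$$
It commutes with dots.

Each of the four saddles from $e_1,e_2$ to $e_1e_2,e_2e_1$ joins a cap to a through strand on one side of the waist. So a saddle $S\to o$ also defines a saddle $S^c\to o^c$. These saddles commute with $\kappa$ by functoriality of Khovanov homology, and with $\kappa'$ because disjoint saddles in $F$ commute. Since $\kappa_S$ is onto, they commute with the maps $\Phi_S$. Hence these maps descend to the cokernels, and this defines $\Phi$.

We now compute $[\Sigma_o]$. In each band, the two ribbons meet a cross section next to $Y$ in the straight arcs $(12)$ and $(34)$. This cross section lies before $Y$ if $o$ has the term $e_1e_2$ there, and after $Y$ if it has $e_2e_1$. (In the second case, use that $\Delta$ preserves this pair of arcs.)

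Cutting $\Sigma_o$ along the arcs $(12)$ replaces $Y$ by $e_1Y$ or $Ye_1$. These tangles are isotopic to $e_1e_2$ and $e_2e_1$, and the arc $(34)$ becomes the waist. Cutting along the arcs $(34)$ as well leaves disjoint disks in $\R^3$, whose class is $1\otimes\dots\otimes1$. Hence $[\Sigma_o]$ is the image of $\kappa_o(1\otimes\dots\otimes1)$ under the maps
$$e_1e_2\simeq\cx{e_1Y}\to\cx Y,\qquad e_2e_1\simeq\cx{Ye_1}\to\cx Y.$$

We claim that these are the inclusions of the top terms of (\ref{Y}). As in the proof of Lemma \ref{states}, the first map is the second Reidemeister equivalence $e_1e_2\to\cx{e_1\sigma_2\sigma_1}$, followed by the inclusion of the negative smoothing of the first crossing of $Y$. Its component in the smoothing $e_1\cdot e_2\cdot1$ is the identity. Its other component lies in $e_1\cdot1\cdot e_1$.

The elimination leading to (\ref{Y}) is the identity on $e_1\cdot e_2\cdot1$, and it maps $e_1\cdot1\cdot e_1$ only to the term $e_2e_1$. There is no nonzero morphism $e_1e_2\to e_2e_1$ of quantum degree zero. So the first map is the inclusion. For the second map, use the symmetric elimination. The two eliminations differ by a homotopy equivalence of (\ref{Y}) of quantum degree zero. Over $\Z/2$ this is the identity, since the five terms are distinct crossingless matchings.

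Therefore $[\Sigma_o]\in H^{h_0}(L)$ is represented by $\kappa_o(1\otimes\dots\otimes1)$, and $\Phi[\Sigma_o]=z_o$. \qed

\subsection{Machines (Proposition \ref{machine})}\label{p_machine}

We record configurations as words of length $n$. For tape symbols $a$ and machine states $q$, use the following letters:
\begin{itemize}
\item $a^-$ and $a^+$, for cells to the left and to the right of the head;
\item $[q,a]$, for the head;
\item $\langle q,a\rangle_r$ and $\langle q,a\rangle_l$, for a cell that the head is about to enter, moving right or left.
\end{itemize}
Write $U^-$ and $U^+$ for possibly empty strings of letters $a^-$ and $a^+$. The \emph{legal} words are
$$U^-[q,a]\,U^+,\qquad U^-[q,a]\langle q',a'\rangle_r\,U^+,\qquad U^-\langle q',a'\rangle_r\,U^+,$$
and the mirror images of the last two forms. In the second form, the instruction for $(q,a)$ must move right into the state $q'$. In the third, $U^-$ must be non-empty. A word is legal exactly when each pair of consecutive letters is of a permitted kind, the first letter is not $a^+$ or $\langle q,a\rangle_r$, and the last is not $a^-$ or $\langle q,a\rangle_l$.

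The \emph{moves} are the replacements
$$a^+\to\langle q,a\rangle_r,\qquad a^-\to\langle q,a\rangle_l,\qquad\langle q,a\rangle_r\to[q,a],\qquad\langle q,a\rangle_l\to[q,a],$$
together with $[q,a]\to b^-$ or $[q,a]\to b^+$, when the instruction for $(q,a)$ writes $b$ and moves right or left, respectively.

Inspection of the three forms shows that at most one move takes a given legal word to a legal word, and that three consecutive moves perform one step of the machine. Join two legal words if they differ by a move. Since the machine halts, the component of the initial word $s$ is a tree. This tree contains exactly one word admitting no move, namely the final configuration.

The vertices of $G$ are the pairs consisting of a position and a letter allowed in it, together with one more vertex $z$. The edges are as follows.
\begin{itemize}
\item Two letters in the same position are joined by a single edge if a move relates them, and by a double edge otherwise.
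\item Letters in consecutive positions are joined by a double edge if the pair is not permitted.
\item The vertex $z$ is joined by a double edge to every letter in the first position, except the head letter of the accepting configuration.
\end{itemize}
We may assume that there are at least three tape symbols. Drawing parallel edges next to each other, we satisfy the hypotheses of Proposition \ref{conn}.

Call a legal word \emph{accepting} if it begins with the exceptional letter. Such a word admits no move. For a legal word $w$, let $\OO(w)$ be the set of orientations in which all $n$ letters of $w$ are sinks. No other letter is then a sink, and $z$ can be a sink only if $w$ is accepting. If $w$ is not accepting, all members of $\OO(w)$ therefore have $n$ sinks, and they are joined by level flips.

Let $w$ be non-accepting, and flip one edge in a member of $\OO(w)$. If the edge misses the letters of $w$, we stay in $\OO(w)$. Otherwise it joins a letter $u$ of $w$ to a vertex $v$. The flip destroys the sink $u$, and can create only the sink $v$. If it does so, then the edge is single and $v$ has no other neighbor in $w$. This means that replacing $u$ by $v$ gives a legal word $w'$ adjacent to $w$, and the flip lies in $\OO(w')$.

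Conversely, every legal word adjacent to $w$ is reached in this way from some member of $\OO(w)$. First direct towards $v$ all its other edges, and then flip.

Take any $o\in\OO(s)$. Let $f$ be the accepting configuration, and let $o'\in\OO(f)$ have exactly one edge leaving $z$. Flipping that edge creates a sink and destroys none, which gives (1).

If the machine accepts, level flips take $o$ to a member of $\OO(f)$ in which $z$ is not a sink. These members are the vertices of a cube lying outside a face of codimension at least two. So they are joined to one another by level flips, and (2) follows.

If the machine rejects, the component of $s$ contains no accepting word. The union of the sets $\OO(w)$ over this component is then closed. A level flip changes $w$ by at most one move, and the final word has distance $3t$ from $s$ in the tree. This gives (3). \qed

\subsection{Closed surfaces (Proposition \ref{closed})}\label{p_closed}

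One implication is the uniqueness of regular neighborhoods. For the other, an isotopy from $\Sigma^*$ to $\Sigma'^*$ matches the components of genus at least two, the sides of them that contain the tori, and the thin solid tori. So we may assume that $\partial\Sigma=\partial\Sigma'=K$, and that a handlebody $N$ is a regular neighborhood of both surfaces.

Choose arcs cutting $\Sigma$ into a disk. They extend to meridian disks $Q_j$ of $N$, which cut $N$ into a ball. Each $Q_j$ meets $K$ in two points, so in general position it meets $\Sigma'$ in one arc and some circles. Each circle bounds a disk in $\Sigma'$, since $\Sigma'\to N$ is a homotopy equivalence. Innermost disk isotopies remove the circles that do not surround the arc.

Suppose a circle remains, and take an outermost one in $Q_j$. The annulus outside it, together with a parallel copy of its disk in $\Sigma'$, shows that $\partial Q_j$ is null-homotopic in $N-\Sigma'\cong\partial N\times[0,1)$. This is false. Hence, after an isotopy preserving $K$, we have $\Sigma'\cap Q_j=\Sigma\cap Q_j$ for all $j$.

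The part of $\Sigma'$ in the ball now has the same single boundary curve as the part of $\Sigma$. It also has the same Euler characteristic, so it is a disk. Remove from the ball a thin neighborhood of the arcs of $K$. The result is a handlebody whose fundamental group is free on the meridians $\mu_1,\dots,\mu_r$ of those arcs.

The boundaries of our two disks differ by twists along these meridians, so the boundary of the second represents $\mu_1^{t_1}\cdots\mu_r^{t_r}$ for some integers $t_i$. Hence all $t_i$ vanish. Two disks with the same boundary in a handlebody are isotopic, and the proposition follows. \qed

\subsection{Long isotopies (Theorem \ref{length})}\label{p_length}

Apply Proposition \ref{machine} to a binary counter on $O(n)$ cells, which rejects after at least $2^n$ steps. Let $o''$ be the orientation given by part (3). Take the disks $E_e$ and the surfaces $\Sigma_o$ and $\Sigma_{o''}$. They are connected by Proposition \ref{conn}, isotopic by Proposition \ref{flip}, and incompressible by Corollary \ref{criterion}.

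Let $\Sigma\subset V$ be isotopic to $\Sigma_o$ rel $L$ and transverse to the disks $E_e$. It meets each disk in two arcs and some circles, and the arcs define an orientation $o(\Sigma)$ of $G$. Since $\Sigma$ is incompressible and $V$ is irreducible, innermost disk isotopies remove the circles without changing the arcs. The pieces of $\Sigma$ in the balls are then incompressible, so they are disks. Thus $\Sigma$ is isotopic to $\Sigma_{o(\Sigma)}$, and $k(o(\Sigma))=k(o)$ by (\ref{chi}).

During a generic isotopy, $o(\Sigma)$ changes only at saddle tangencies, and then on one edge. So each change is a level flip. By Proposition \ref{machine}(3), at least $2^n$ of them are needed. \qed

\end{document}
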